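\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{awlog}[thm]{Additional Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{thm}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\CC}{\ensuremath{\mathcal C}}
\newcommand{\Bplus}{\mathbf B_+}

\begin{document}

\title[A cone theorem in positive genus]{A cone theorem in positive genus \\ for log canonical pairs}
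\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X, \Delta)$ be a projective log canonical pair of dimension $n$ such that $r(K_X + \Delta)$ is Cartier. The cone theorem describes the extremal rays on which $K_X + \Delta$ is negative in terms of rational curves. We treat the rays on which it is positive: each of them is a limit of rays spanned by irreducible curves $C$ whose geometric genus satisfies $2g(C) - 2 \le n^4 r \, (K_X + \Delta) \cdot C$.

This is a converse to inequalities of Bogomolov--Miyaoka--Vojta type. If $K_X + \Delta$ is ample, it shows that every divisor class whose degree on curves is bounded by their genus is dominated, in the nef order, by a universal multiple of $r(K_X + \Delta)$. We also prove a birational version, for covering families of curves on Campana orbifolds of general type, with a constant depending only on the dimension.

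As applications, we obtain a Schwarz lemma for morphisms to algebraically hyperbolic varieties and a Milnor--Wood inequality on log canonical pairs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of main result}

\subsection{Motivation}

It is a recurring principle that the canonical class controls all the positivity that the differential forms of a variety can have. We start from the following instance of it.

\begin{thm}[Bogomolov--Sommese vanishing, Graf \cite{Gra15}] \label{thm:Graf}
A reflexive rank one sheaf of logarithmic $p$-forms on a complex projective log canonical pair has Kodaira--Iitaka dimension at most $p$. \qed
\end{thm}

As Graf observes, it follows that a pair carrying a big sheaf of $p$-forms is of log general type. Campana and P\u aun \cite{CP19} later proved that on a log smooth pair with pseudoeffective log canonical class, this class dominates the line subsheaves of all tensor powers of the logarithmic cotangent sheaf.

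\subsection*{Differential forms and the genus of curves}
One of the main uses of such sheaves is to bound the degree of a curve $C$ by its geometric genus $g(C)$. Bogomolov \cite{Bog77}, Lu--Miyaoka \cite{LM95} and Miyaoka \cite{Miy08} obtained bounds of this kind on surfaces with $c_1^2 > c_2$. The conjectures of Lang and Vojta predict that
\[ K_X \cdot C \le \mathrm{const} \cdot \bigl( 2g(C) - 2 \bigr) \]
on every variety of general type, away from a proper closed subset. See \cite{ACG12} for a discussion of the constant, and \cite{SMT26} for very recent progress on surfaces.

This suggests a form of the principle that makes no reference to differential forms. Suppose that a class $L$ satisfies $L \cdot C \le 2g(C) - 2$ for all curves $C$, for whatever reason. The reason might be a jet differential, a negatively curved metric, or a bounded cohomology class. \emph{Is $L$ then dominated by a universal multiple of $K_X$?} By duality, this is an existence problem. One has to find, in every extremal direction of the cone of curves, a curve whose genus is not much larger than its canonical degree.

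\subsection*{Earlier results}
On the $K_X$-negative side, the existence problem is solved by the cone theorem of Mori \cite{Mor82}, which Ambro and Fujino extended to log canonical pairs \cite{Amb03, Fuj11}. Its birational counterpart is the characterization of uniruled varieties by Miyaoka--Mori and Boucksom--Demailly--P\u aun--Peternell \cite{MM86, BDPP13}.

These theorems are silent about the $K_X$-positive side, where the cone may be round and an extremal ray need not contain any curve. Two special cases there are immediate. If the Picard number is one, effective base point freeness \cite{AS95} provides suitable complete intersections. If the ray is spanned by a negative curve on a smooth surface, the adjunction formula applies. Beyond this, the closest results we know of are differential geometric: Yau's Schwarz lemma \cite{Yau78}, the estimates of Wu and Yau \cite{WY16}, and Gromov's bound for bounded cohomology classes in terms of Ricci curvature \cite{Gro82}. They answer the question on manifolds, for classes $L$ of a particular origin, and they do not produce curves.

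\subsection{Main result}

We solve the existence problem for all positive extremal rays, on arbitrary log canonical pairs. The boundary is taken into account by the following invariant.

\begin{dfn}[Logarithmic genus] \label{dfn:chi}
For a pair $(X, \Delta)$ and an irreducible curve $C \subset X$, set
\[ \chi_\Delta(C) := 2g(C) - 2 + \sup_{\Delta_1} \, \Delta_1 \cdot C, \]
where $\Delta_1$ runs over the $\Q$-Cartier divisors with $0 \le \Delta_1 \le \Delta$ and $C \not\subset \supp \Delta_1$.
\end{dfn}

Thus $\chi_\Delta(C) \ge 2g(C) - 2$. If $X$ is smooth, $\Delta$ is reduced and $C \not\subset \Delta$, then $\chi_\Delta(C)$ is at least the negative of the Euler number of the normalization of $C \setminus \Delta$.

\begin{thm}[Cone theorem in positive genus] \label{thm:main}
Let $(X, \Delta)$ be a complex projective log canonical pair of dimension $n$, and let $r$ be a positive integer such that $r(K_X + \Delta)$ is Cartier. Let $R \subset \NE(X)$ be an extremal ray with $(K_X + \Delta) \cdot R > 0$. Then there are irreducible curves $C_i \subset X$ such that the rays $\R_{\ge 0}[C_i]$ converge to $R$ and
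\[ \chi_\Delta(C_i) \le n^4 r \, (K_X + \Delta) \cdot C_i. \]
If $R$ is exposed and irrational, then $n^4 r$ may be replaced by any number greater than $n^2 - n + 1$.
\end{thm}

The constant does not involve the Picard number, the volume or any other Chern number of $X$. Together with the classical cone theorem, this accounts for the whole cone of curves in the general type case.

\begin{cor}[see Section \ref{sec:cone}] \label{cor:cone}
Let $(X, \Delta)$, $n$ and $r$ be as in Theorem \ref{thm:main}, and let $\mathcal S$ be the set of irreducible curves $C$ with $\chi_\Delta(C) \le n^4 r \, (K_X + \Delta) \cdot C$.
\begin{enumerate}
\item If $K_X + \Delta$ is ample, then $\NE(X)$ is the closed convex cone generated by $\mathcal S$.
\item If $(X, \Delta)$ is klt and $K_X + \Delta$ is big, then $\NE(X)$ is the closed convex cone generated by $\mathcal S$ and the rational curves.
\end{enumerate}
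\end{cor}

\subsection{Outline of the proof}

\subsubsection{Proof in a simple setting}
Let $X$ be a smooth surface and $\Delta = 0$. Suppose that $R$ is spanned by a nef divisor $\theta$ with $\theta^2 = 0$ and $K_X \cdot \theta > 0$. For large $m$ the divisor $K_X + m\theta$ is ample, so there is a smooth curve
\[ C_m \in \bigl| K_X + 4(K_X + m\theta) \bigr| = \bigl| 4m\theta + 5K_X \bigr|. \]
The rays of these curves tend to $R$. The genus of a curve of degree about $m$ usually grows like $m^2$, but here the quadratic term vanishes. Indeed,
\[ C_m^2 = 40m \, K_X \cdot \theta + O(1) \quad \text{and} \quad K_X \cdot C_m = 4m \, K_X \cdot \theta + O(1). \]
Hence $(2g(C_m) - 2)/(K_X \cdot C_m)$ tends to $11$. The number $K_X \cdot \theta$, about which we know nothing, has cancelled.

\subsubsection{Proof in the general case}
Three additional points have to be dealt with.
\begin{itemize}
\item[---] A nef class $\theta$ supporting $R$ may be irrational. We replace $m\theta$ by nearby lattice points.
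\item[---] The class $\theta$ may be big. Then the cancellation only takes place on a subvariety $W$, whose degree is out of control. We choose $W$ to be a log canonical centre for a boundary built from $\theta$. Subadjunction then bounds $K_W$ by $K_X + \Delta + s\theta$. The number $s$ is again out of control, but $\theta$ vanishes on $R$.
\item[---] The numerical dimension of $\theta|_W$ is arbitrary. It turns out to affect only a quotient of two binomial coefficients, which is at most $n$.
\end{itemize}
Lattice points near the boundary of the nef cone are familiar from the proof of the rationality theorem \cite[Sec.~3.4]{KM98} and from Wilson's work on Calabi--Yau threefolds \cite{Wil89}. Curves whose genus is linear in their degree also appear in Dujardin's laminarity criterion \cite{Duj03}.

\subsection{Further results}

For curves passing through a general point we prove a statement in which the Cartier index does not occur. If $D$ is big and $L$ is nef and not numerically trivial, set
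\[ \tau(D, L) := \sup \{ t \ge 0 \mid D - tL \text{ is big} \} \in (0, \infty). \]
For a closed subset $\Sigma$ and a curve $C \not\subset \Sigma$ with normalization $\nu$, set
\[ e_\Sigma(C) := 2g(C) - 2 + \# \, \nu^{-1}(\Sigma). \]

\begin{thm}[Covering families of small genus] \label{thm:cover}
Fix $n$ and a set $I \subset [0,1] \cap \Q$ satisfying the descending chain condition. There is a constant $c = c(n, I)$ with the following property. Let $(X, \Delta)$ be a projective log canonical pair of dimension $n$, with coefficients in $I$ and with $K_X + \Delta$ big. Let $L \not\equiv 0$ be a nef $\R$-Cartier class. Set $\tau = \tau(K_X + \Delta, L)$ and $\Sigma = X_{\mathrm{sg}} \cup \supp \Delta$. Then $X$ has a covering family of curves whose general member $C$ satisfies
\[ \tau \, L \cdot C \;\le\; (K_X + \Delta) \cdot C \;\le\; e_\Sigma(C) \;\le\; c \, \tau \, L \cdot C. \]
\end{thm}

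So the smallest ratio of genus to degree among covering curves equals the pseudoeffective threshold of $K_X + \Delta$, up to a bounded factor. For Campana's \CC-pairs, whose coefficients are $1$ or of the form $1 - 1/m$, the factor depends only on $n$.

For canonically polarized manifolds, Theorem \ref{thm:cover} follows quickly from \cite{AS95} and Siu's bigness criterion. In general no bounded pluricanonical system is free, and we have to show that its moving part retains a definite share of the volume.

\subsection{Applications of Theorem \ref{thm:main}}

The question raised above has a positive answer in the following form.

\begin{cor}[see Section \ref{sec:Schwarz}] \label{cor:dominate}
Let $(X, \Delta)$, $n$ and $r$ be as in Theorem \ref{thm:main}, with $K_X + \Delta$ ample. Let $L$ be any $\R$-Cartier class such that $L \cdot C \le \max \{ \chi_\Delta(C), 0 \}$ for all irreducible curves $C$. Then $n^4 r (K_X + \Delta) - L$ is nef.
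\end{cor}

From this we deduce a Schwarz lemma in which the curvature hypothesis on the target is replaced by Demailly's algebraic hyperbolicity (Corollary \ref{cor:Schwarz}), and a Milnor--Wood inequality for singular varieties (Corollary \ref{cor:MW}).

Our results go in the direction opposite to the Lang--Vojta conjectures and do not prove them. We also leave open the case of rays on which $K_X + \Delta$ vanishes; see Section \ref{sec:sharp}.

\subsection{Outline of the paper}

Part \ref{part:I} fixes notation and constructs the subvariety $W$. Part \ref{part:II} contains the proofs of Theorems \ref{thm:main} and \ref{thm:cover}, followed by examples. The corollaries are derived in Part \ref{part:III}.

\part{TECHNICAL PREPARATIONS} \label{part:I}

\section{Setup of notation}

\subsection{Pairs}
We work over $\C$. A \emph{pair} consists of a normal variety $X$ and an effective $\Q$-divisor $\Delta$ such that $K_X + \Delta$ is $\Q$-Cartier. For singularities of pairs we follow \cite{KM98}. A subvariety $W \subsetneq X$ is a \emph{log canonical centre} if the pair is log canonical at the generic point of $W$ and some divisor over $X$ with centre $W$ has log discrepancy zero. The pair need not be log canonical elsewhere.

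\subsection{Cones}
For numerical classes we write $D \preceq D'$ if $D' - D$ is pseudoeffective. A ray $R \subset \NE(X)$ is \emph{exposed} if $R = \NE(X) \cap \theta^\perp$ for some nef class $\theta \in N^1(X)_\R$. If the Picard number is one, we take $\theta = 0$. A ray is \emph{irrational} if it contains no nonzero rational class.

By Straszewicz's theorem \cite[Thm.~18.6]{Roc70}, applied to a compact slice of $\NE(X)$, every extremal ray is a limit of exposed rays. If $\theta$ exposes $R$ and $N \cdot R > 0$, then $N + m\theta$ is ample for all large $m$, by Kleiman's criterion and compactness.

\subsection{Covering families}
A \emph{covering family} is an irreducible algebraic family of irreducible curves whose union is dense. A pseudoeffective class has nonnegative degree on its general member.

\section{Subadjunction along the null locus} \label{sec:null}

\subsection{Known results}
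We use three theorems. The first is the log canonical version of the Angehrn--Siu theorem.

\begin{thm}[Effective freeness, {\cite[Thm.~1.1]{Fuj10}}] \label{thm:free}
Let $(X, \Delta)$ be a projective log canonical pair of dimension $n$ and $M$ a Cartier divisor. Assume that $A = M - (K_X + \Delta)$ is ample and that $A^{\dim V} \cdot V > \binom{n+1}{2}^{\dim V}$ for every positive-dimensional subvariety $V$. Then $|M|$ is base point free. \qed
\end{thm}

The second goes back to Kawamata \cite{Kaw98}.

\begin{thm}[Subadjunction, {\cite[Thm.~1.1]{FH23}}] \label{thm:subadj}
Let $W$ be a log canonical centre of a projective pair $(X, \Delta)$, with normalization $W^\nu$. Then $(K_X + \Delta)|_{W^\nu} - K_{W^\nu}$ is $\R$-linearly equivalent to the sum of an effective divisor and the push-forward of a nef divisor from a birational model of $W^\nu$. \qed
\end{thm}

The third extends a theorem of Nakamaye. Recall that the \emph{augmented base locus} $\Bplus(\theta)$ is the stable base locus of $\theta - A$, for any sufficiently small ample class $A$ such that $\theta - A$ is rational \cite{ELMNP06}.

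\begin{thm}[Null loci, \cite{Bir17}] \label{thm:null}
If $\theta$ is a nef $\R$-Cartier class on a projective variety, then $\Bplus(\theta)$ is the union of the positive-dimensional subvarieties $V$ with $\theta^{\dim V} \cdot V = 0$. \qed
\end{thm}

\subsection{Main result of this section}

\begin{prp} \label{prp:null}
Let $(X, \Delta)$ be a projective log canonical pair and $\theta \in N^1(X)_\R$ a nef class that is not ample. Then there are a subvariety $W \subset X$ of dimension $d \ge 1$ and a number $s \ge 0$ with the following properties.
\begin{enumerate}
\item We have $\theta^d \cdot W = 0$.
\item Let $M$ be an ample Cartier divisor on $X$. Let $\Delta_1$ be a $\Q$-Cartier divisor with $0 \le \Delta_1 \le \Delta$ and $W \not\subset \supp \Delta_1$. Then
\[ K_{W^\nu} \cdot (M|_{W^\nu})^{d-1} \le (K_X + \Delta - \Delta_1 + s\theta) \cdot M^{d-1} \cdot W. \]
\end{enumerate}
\end{prp}

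\begin{proof}
If $\theta$ is not big, take $W = X$ and $s = 0$. So assume that $\theta$ is big. Then $\Bplus(\theta)$ is a nonempty proper closed subset. Let $W$ be one of its irreducible components.

By Theorem \ref{thm:null}, a general point of $W$ lies on a positive-dimensional subvariety $V$ with $\theta^{\dim V} \cdot V = 0$, and $V$ must be contained in $W$. In particular $d \ge 1$. If $\theta|_W$ were big, it would be the sum of an ample class and an effective divisor, and every such $V$ would lie in the support of that divisor. Therefore $\theta|_W$ is not big, which is (1).

Choose an ample class $A$ and a Cartier divisor $D \equiv k(\theta - A)$, $k > 0$, such that the base ideal $\mathfrak b$ of $|D|$ has zero set $\Bplus(\theta)$. Take a common log resolution of $(X, \Delta)$ and $\mathfrak b$, and set
\[ t := \min_E \frac{A_{X, \Delta}(E)}{\ord_E \mathfrak b} \ge 0. \]
Here $A_{X, \Delta}$ denotes the log discrepancy, and $E$ runs over the prime divisors on the resolution whose centre is $W$. For an integer $\ell > t$ and general $D_1, \dots, D_\ell \in |D|$, set $\Gamma := \frac t\ell (D_1 + \cdots + D_\ell)$.

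On the resolution, the moving parts of the $D_j$ are general members of a free linear system and occur with coefficient less than one. Near the generic point of $W$, the zero set of $\mathfrak b$ is just $W$. So the choice of $t$ makes $W$ a log canonical centre of $(X, \Delta + \Gamma)$. Since $W \not\subset \supp \Delta_1$, it is also a log canonical centre of $(X, \Delta - \Delta_1 + \Gamma)$. Theorem \ref{thm:subadj} now gives
\[ K_{W^\nu} \cdot (M|_{W^\nu})^{d-1} \le (K_X + \Delta - \Delta_1 + \Gamma) \cdot M^{d-1} \cdot W. \]
As $\Gamma \equiv tk(\theta - A)$ and $A$ is ample, (2) holds with $s = tk$.
\end{proof}

\part{PROOF AND SHARPNESS OF MAIN RESULTS} \label{part:II}

\section{Proof of Theorem \ref*{thm:main}} \label{sec:proof}

We prove a more precise statement for exposed rays. Set $a := \binom{n+1}{2} + 1$.

\begin{prp} \label{prp:exposed}
Let $(X, \Delta)$ be a projective log canonical pair of dimension $n$, and let $\gamma$ span an exposed ray of $\NE(X)$ with $(K_X + \Delta) \cdot \gamma > 0$. Let $N$ and $N'$ be Cartier divisors such that
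\[ N \cdot \gamma > 0 \quad \text{and} \quad N' \cdot \gamma > (K_X + \Delta) \cdot \gamma. \]
Then there are irreducible curves $C_m$ and numbers $t_m > 0$ such that $t_m [C_m] \to \gamma$ and
\[ \limsup_m \, t_m \, \chi_\Delta(C_m) \le (K_X + \Delta) \cdot \gamma + n(n-1) \, (N' + aN) \cdot \gamma. \]
\end{prp}

The proof of the proposition takes up Steps 1 to 3. Step 4 deduces the theorem.

\subsection{Step 1: Free linear systems near the supporting class}

Let $\theta$ be a nef class exposing $R = \R_{\ge 0} \gamma$. By Dirichlet's approximation theorem, there is an unbounded set of positive integers $m$, and there are Cartier divisors $\Theta_m$, such that
\[ \Theta_m - m\theta \longrightarrow 0 \quad \text{in } N^1(X)_\R. \]
All limits below are taken along this set. Define
\[ M_m := N' + aN + (a+1) \Theta_m. \]

\begin{clm} \label{clm:free}
For large $m$, the divisor $M_m$ is ample and base point free.
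\end{clm}

\begin{proof}
The classes $N$, $N'$ and $N' - (K_X + \Delta)$ are positive on $R$. Hence each of them becomes ample after adding $\Theta_m$, for large $m$. In particular $M_m$ is ample. Moreover,
\[ M_m - (K_X + \Delta) = \bigl( N' - (K_X + \Delta) + \Theta_m \bigr) + a (N + \Theta_m) \]
is the sum of an ample class and $a$ times an ample Cartier divisor. Its top self-intersection on a subvariety $V$ is therefore at least $a^{\dim V}$, and Theorem \ref{thm:free} applies.
\end{proof}

Fix $m_0$ such that $A := N' + aN + m_0 \theta$ is ample. With $\lambda_m := (a+1)m - m_0$, we have
\begin{equation} \label{eqn:M}
M_m \equiv \lambda_m \theta + A_m, \qquad \text{where } \lambda_m \to \infty \text{ and } A_m \to A.
\end{equation}

\subsection{Step 2: Construction of the curves}

Let $W$, $d$ and $s$ be given by Proposition \ref{prp:null}. They do not depend on $m$. On $W^\nu$, intersect $d - 1$ general members of the free and ample system obtained by pulling back $|M_m|$. By Bertini's theorem the result is a smooth irreducible curve contained in the smooth locus of $W^\nu$. It maps birationally onto a curve $C_m \subset W$ of class $M_m^{d-1} \cdot W$. For $d = 1$ this simply means $C_m = W$.

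\begin{clm} \label{clm:genus}
We have $\chi_\Delta(C_m) \le \bigl( K_X + \Delta + s\theta + (d-1) M_m \bigr) \cdot C_m$.
\end{clm}

\begin{proof}
By adjunction on the smooth locus of $W^\nu$,
\[ 2g(C_m) - 2 = K_{W^\nu} \cdot (M_m|_{W^\nu})^{d-1} + (d-1) \, M_m \cdot C_m. \]
Let $\Delta_1$ be as in Definition \ref{dfn:chi}. Its support does not contain $C_m$, hence does not contain $W$. Proposition \ref{prp:null}(2) then bounds $2g(C_m) - 2 + \Delta_1 \cdot C_m$ by the asserted quantity.
\end{proof}

\subsection{Step 3: Passing to the limit}

Let $\mu$ be the largest integer such that
\[ v := \theta^\mu \cdot A^{d - \mu} \cdot W > 0. \]
Since $\theta^d \cdot W = 0$, we have $0 \le \mu \le d - 1$.

For $j > \mu$, the product of $\theta^j \cdot W$ with any $d - j$ divisor classes is zero. To see this, note that for nef classes the product is nonnegative and at most a multiple of $\theta^j \cdot A^{d-j} \cdot W = 0$, and that nef classes span $N^1(X)_\R$. Expanding the powers of \eqref{eqn:M}, we obtain
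\begin{align*}
\lambda_m^{-\mu} \, [C_m] &\longrightarrow \gamma' := \binom{d-1}{\mu} \, \theta^\mu \cdot A^{d-1-\mu} \cdot W, \\
\lambda_m^{-\mu} \, M_m \cdot C_m &\longrightarrow \binom{d}{\mu} \, v = \frac{d}{d - \mu} \, A \cdot \gamma'.
\end{align*}

The class $\gamma'$ lies in $\NE(X)$. It is nonzero because $A \cdot \gamma' > 0$, and it satisfies $\theta \cdot \gamma' = 0$. So it spans $R$. The assertion of the proposition is invariant under scaling $\gamma$, so we may assume that $\gamma = \gamma'$ and take $t_m = \lambda_m^{-\mu}$. Now Claim \ref{clm:genus} gives
\[ \limsup_m \, t_m \, \chi_\Delta(C_m) \le (K_X + \Delta) \cdot \gamma + \frac{d(d-1)}{d - \mu} \, A \cdot \gamma. \]
Finally, $A \cdot \gamma = (N' + aN) \cdot \gamma$ and $d(d-1)/(d - \mu) \le n(n-1)$. This proves Proposition \ref{prp:exposed}. \qed

\subsection{Step 4: End of proof}

If $n = 1$, take $C_i = X$, for which $\chi_\Delta(X) = \deg (K_X + \Delta)$. Assume from now on that $n \ge 2$.

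First let $R$ be exposed. Apply Proposition \ref{prp:exposed} with $N = r(K_X + \Delta)$ and $N' = 2N$. Since $1 + n(n-1)(a+2) < n^4$ for $n \ge 2$, we obtain
\[ \limsup_m \frac{\chi_\Delta(C_m)}{(K_X + \Delta) \cdot C_m} \le 1 + n(n-1)(a+2) \, r < n^4 r. \]
So the required inequality holds for all large $m$.

An arbitrary extremal ray $R$ with $(K_X + \Delta) \cdot R > 0$ is a limit of exposed rays, and $K_X + \Delta$ is positive on almost all of them. A diagonal sequence of the curves just constructed proves the first assertion of the theorem.

If $R = \R_{\ge 0} \gamma$ is exposed and irrational, the degrees of Cartier divisors on $\gamma$ form a dense subgroup of $\R$. We can then choose $N \cdot \gamma$ and $(N' - K_X - \Delta) \cdot \gamma$ positive and arbitrarily small. The bound of Proposition \ref{prp:exposed} becomes arbitrarily close to $(n^2 - n + 1) \, (K_X + \Delta) \cdot \gamma$. This is the second assertion. \qed

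\section{Proof of Theorem \ref*{thm:cover}} \label{sec:cover}

\subsection{Step 1: Counting adjoint sections}

The following lemma takes the place of effective freeness. We prove it by degenerating to the toric variety of a Newton--Okounkov body. The idea of extracting positivity from such degenerations is taken from Ito \cite{Ito13} and Witt Nystr\"om \cite{WN18}, and we include the argument for completeness.

\begin{lem} \label{lem:sections}
Let $X$ be a projective manifold of dimension $n$, and let $G$ be a divisor such that $|G|$ defines a birational map onto its image. Then
\[ h^0 \bigl( X, K_X + (n+2)G \bigr) \ge \vol(G)/n!. \]
\end{lem}

\begin{proof}
\emph{Lattice points.} At a general point $x$, choose local coordinates of the form $z_i = s_i/s_0$, where $s_0, \dots, s_n \in H^0(X, G)$ and $s_0(x) \ne 0$. Write $\mathrm{NO}(\cdot)$ for the Newton--Okounkov body defined by the lexicographically smallest exponent in $z$. Then $\mathrm{NO}(G)$ contains the standard simplex $S$ and has Euclidean volume $\vol(G)/n!$, by \cite[Thm.~A]{LM09}.

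Choose $D \sim (n+2)G$ with $x \notin \supp D$. We have $\mathrm{NO}(D) \supset \mathrm{NO}(G) + (n+1)S$. For $p \in \mathrm{NO}(G)$, the lattice point $\lfloor p \rfloor + (1, \dots, 1)$ differs from $p$ by a vector in $(0,1]^n$, and this cube lies in the interior of $(n+1)S$. So the set $\mathcal B$ of interior lattice points of $\mathrm{NO}(D)$ has at least $\vol(G)/n!$ elements.

There are an integer $k > 0$ and finitely many rational functions $f_j \in H^0(X, kD)$, with smallest exponents $\alpha_j$, such that $\mathcal B$ lies in the interior of the convex hull of the points $\alpha_j/k$. Choose integers $w_1 \gg \cdots \gg w_n > 0$ such that $z^{\alpha_j}$ is the only monomial of lowest $w$-weight in $f_j$, for each $j$.

\emph{The degeneration.} On $X \times \mathbb A^1$, let $E$ be the monomial divisorial valuation at $(x, 0)$ with weights $(w, 1)$ in the coordinates $(z, t)$. Its residue field is $\C(y_1, \dots, y_n)$, where $y_i = z_i/t^{w_i}$. The function $F_j := t^{-\langle w, \alpha_j \rangle} f_j$ is a unit along $E$, and it restricts to a nonzero multiple of $y^{\alpha_j}$.

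Choose a projective birational morphism $\cX \to X \times \mathbb A^1$ such that $\cX$ is smooth, $E$ is a divisor on $\cX$, and the $F_j$ define a morphism to projective space. Set $Z := -\min_j \divi(F_j)$, the minimum being taken coefficientwise. The $F_j$ generate $\cO_\cX(Z)$, and
\[ Z|_E = -\min_j \divi(y^{\alpha_j}). \]
We may assume that $\supp Z$ and the central fibre $\cX_0$ together have simple normal crossings.

The divisor $Z$ is nef over $\mathbb A^1$. It is also big over $\mathbb A^1$, because $Z^n \cdot \cX_0 \ge (Z|_E)^n > 0$. By relative Kawamata--Viehweg vanishing, the line bundle $\mathscr L := \cO_\cX(K_\cX + \lceil Z/k \rceil)$ has no higher direct images on $\mathbb A^1$. By cohomology and base change, $h^0(\cX_t, \mathscr L|_{\cX_t})$ is independent of $t$.

On a general fibre, $\lceil Z/k \rceil$ is at most the pull-back of $D$. The central fibre is $\cX_0 = E + E'$, where $E'$ does not contain $E$. Hence $\cO_{\cX_0}$ contains $\cO_E(-E') \cong \cO_E(E)$, and we conclude that
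\begin{equation} \label{eqn:degen}
h^0(X, K_X + D) \ge h^0 \bigl( E, K_E + \lceil Z|_E / k \rceil \bigr).
\end{equation}

\emph{Monomial forms.} For $\beta \in \mathcal B$, consider the form $\eta_\beta := y^\beta \, \frac{dy_1}{y_1} \wedge \cdots \wedge \frac{dy_n}{y_n}$ on $E$. Let $T \subset E$ be a prime divisor and set $u := (\ord_T y_i)_i$. The coefficient of $T$ in $Z|_E/k$ is $b := -\min_j \langle u, \alpha_j/k \rangle$.

If $u = 0$, then $b = 0$ and $\eta_\beta$ is regular along $T$. If $u \ne 0$, then $\langle u, \beta \rangle + b > 0$ because $\beta$ is an interior point, and therefore
\[ \ord_T \eta_\beta + \lceil b \rceil \ge \langle u, \beta \rangle - 1 + \lceil b \rceil \ge 0. \]
So the $\eta_\beta$ are linearly independent sections contributing to the right-hand side of \eqref{eqn:degen}. The lemma follows.
\end{proof}

\subsection{Step 2: Curve sections of a birational adjoint system}

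\begin{prp} \label{prp:curves}
Let $X$ and $G$ be as in Lemma \ref{lem:sections}, and let $B$ be a reduced divisor with $K_X + B \preceq G$. Then $X$ has a covering family whose general member $C$ satisfies
\[ e_B(C) \le c_n \, \tau(G, L) \, L \cdot C \]
for every nef class $L \not\equiv 0$. Here $c_n = 2n(n+4)(q^n n! + n)$, with $q = n^2 + 4n + 2$.
\end{prp}

\begin{proof}
\emph{The linear system.} Set $M := K_X + (n+3)G$. Since $K_X \preceq G$, we have $M \preceq (n+4)G$. By Lemma \ref{lem:sections} the system $|M - G|$ is nonempty. So $|M|$ is birational, and
\[ h^0(M) \ge h^0(M - G) + h^0(G) - 1 \ge \vol(G)/n! + n. \]
Let $\pi \colon X' \to X$ be a log resolution of $|M|$ and $B$, and let $P$ be the moving part of $\pi^*|M|$. A nondegenerate $n$-fold in $\mathbb P^{h-1}$ has degree at least $h - n$. Hence
\begin{equation} \label{eqn:degree}
P^n \ge \vol(G)/n!.
\end{equation}
The same degree bound shows that $h^0(D) \le \vol(D) + n$ whenever $|D|$ is birational. If $|K_X + B + nM|$ is nonempty, we apply this to $D = K_X + B + nM + G \preceq qG$. In any case, using \eqref{eqn:degree} and $P^n \ge 1$, we obtain
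\begin{equation} \label{eqn:h0}
h^0(K_X + B + nM) \le q^n \vol(G) + n \le (q^n n! + n) \, P^n.
\end{equation}

\emph{The genus.} Let $B'$ be the sum of those components of $\pi^{-1}(B)$ on which $P$ is big. After further blow-ups, which create no new components of this kind, we may assume that $B'$ is smooth. Let $C' \subset X'$ be the intersection of $n - 1$ general members of $|P|$. It is smooth and irreducible, and it is the normalization of $C := \pi(C')$. These curves $C$ form a covering family. The curve $C'$ meets $\pi^{-1}(B)$ only along $B'$, and does so transversally, say in $b$ points.

Kawamata--Viehweg vanishing on $X'$ and on $B'$ shows that $K_{X'} + B' + kP$ has no higher cohomology for $k \ge 1$. By the Koszul complex of $C'$, the restriction map
\[ H^0(X', K_{X'} + B' + nP) \longrightarrow H^0 \bigl( C', K_{C'} + (B' + P)|_{C'} \bigr) \]
is surjective. Its source embeds in $H^0(X, K_X + B + nM)$, and its target has dimension $g(C) - 1 + b + P^n$. Together with \eqref{eqn:h0}, this gives
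\begin{equation} \label{eqn:e}
e_B(C) = 2g(C) - 2 + b \le 2 (q^n n! + n) \, P^n.
\end{equation}

\emph{The degree.} Set $u := (n+4) \, \tau(G, L)$. Then
\[ P - u \, \pi^* L \preceq (n+4) \, \pi^* \bigl( G - \tau(G, L) \, L \bigr), \]
so the left-hand side is not big. Siu's criterion \cite[Thm.~2.2.15]{Laz04} says that a difference $P - Q$ of nef classes is big if $P^n > n \, P^{n-1} \cdot Q$. It follows that $P^n \le n u \, L \cdot C$. Inserting this in \eqref{eqn:e} finishes the proof.
\end{proof}

\subsection{Step 3: End of proof}

Let $\pi \colon Y \to X$ be a log resolution of $(X, \Delta)$ that is an isomorphism over $X \setminus \Sigma$. Let $\Delta_Y$ be the sum of the strict transform of $\Delta$ and the reduced exceptional divisor. We may arrange that $\supp \Delta_Y = \pi^{-1}(\Sigma)$.

Since $(X, \Delta)$ is log canonical, $K_Y + \Delta_Y - \pi^*(K_X + \Delta)$ is effective and exceptional. Passing to $(Y, \Delta_Y)$ and $\pi^* L$ therefore leaves $\tau$ unchanged, and it does not decrease the log canonical degree of a general member of a covering family. After adding $1$ to $I$, we may thus make the following assumption.

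\begin{awlog}
The variety $X$ is smooth, and $B := \lceil \Delta \rceil$ has simple normal crossings and support $\Sigma$.
\end{awlog}

The first two inequalities of the theorem hold for every covering family. The first one holds because $K_X + \Delta - \tau L$ is pseudoeffective.

For the second, normalize the family, cut its base down to dimension $n - 1$ and shrink it. We obtain a smooth family of curves $\mathcal U \to T$ and a dominant generically finite map $f \colon \mathcal U \to X$ such that $S := f^{-1}(B)_{\mathrm{red}}$ is \'etale over $T$. Logarithmic $n$-forms pull back to logarithmic $n$-forms, so $K_{\mathcal U} + S - f^*(K_X + B)$ is effective. Restricting to a general fibre gives
\[ (K_X + \Delta) \cdot C \le (K_X + B) \cdot C \le e_B(C). \]

For the third inequality we use two boundedness theorems for pairs of log general type with coefficients in $I$. There is an integer $m = m(n, I)$ such that $|\lfloor m(K_X + \Delta) \rfloor|$ is birational \cite[Thm.~1.3]{HMX14}. There is also a number $\beta = \beta(n, I) < 1$ such that $K_X + \beta \Delta$ is big \cite[Thm.~8.1]{BZ16}.

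Let $\delta$ be the smallest positive element of $I$, and set $c' := 1/(\delta(1 - \beta))$. Then $B \le \Delta/\delta \preceq c'(K_X + \Delta)$. Replacing $m$ by a multiple, we may assume that $m \ge 2c' + 1$. The divisor $G := \lfloor m(K_X + \Delta) \rfloor$ then satisfies
\[ K_X + B \preceq (1 + c')(K_X + \Delta) \preceq m(K_X + \Delta) - B \le G \le m(K_X + \Delta). \]
So Proposition \ref{prp:curves} applies, and $\tau(G, L) \le m\tau$. Theorem \ref{thm:cover} follows, with $c = m c_n$. \qed

\section{Sharpness of the main results} \label{sec:sharp}

In contrast to the negative case, Theorem \ref{thm:main} cannot be formulated without a limit, and the genus of the curves cannot be kept bounded.

\begin{exm}
Let $X = \mathbb P(\mathscr E)$ be Mumford's ruled surface over a curve of genus $g \ge 2$, where $\mathscr E$ has rank two and degree zero and all its symmetric powers are stable \cite[Sec.~1.5.A]{Laz04}. The cone $\NE(X)$ is spanned by a fibre $F$ and the tautological class $\xi$, and the ray of $\xi$ contains no curve. We have $K_X \equiv -2\xi + (2g-2)F$, so $K_X \cdot \xi > 0$.

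Suppose that the rays of curves $C_i \equiv a_i \xi + b_i F$ tend to the ray of $\xi$. Then $b_i \ge 1$, and so $a_i \to \infty$. The Riemann--Hurwitz formula gives
\[ 2g(C_i) - 2 \ge (2g-2) \, a_i > K_X \cdot C_i. \]
Hence the linear order of growth in Theorem \ref{thm:main} is optimal. We do not claim that the constant $n^4$ is.
\end{exm}

\begin{exm}
Some hypothesis on the coefficients is needed in Theorem \ref{thm:cover}. Let $X = \mathbb P^1$, let $L$ be a point, and let $\Delta$ be supported in three points and of degree $2 + \varepsilon$. Then $\tau = \varepsilon$, whereas $e_\Sigma(X) = 1$. For \CC-pairs, the multiplicities $(2, 3, 7)$ show that $c \ge 42$.
\end{exm}

\begin{rem}[The Cartier index]
Let $X$ be a manifold with $K_X \equiv 0$, and take $\Delta = H/k$ for a smooth very ample divisor $H$. If the constant in Theorem \ref{thm:main} were independent of $r$, then letting $k \to \infty$ would show that $X$ is not algebraically hyperbolic in the sense of \cite{Dem97}. This is expected to be true, but our method does not reach it for rational rays. The same difficulty is the reason why rays with $(K_X + \Delta) \cdot R = 0$ are excluded.
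\end{rem}

\begin{rem}
We do not know whether Theorem \ref{thm:cover} holds without the assumption that $L$ is nef. This would be the analogue of Corollary \ref{cor:cone} for the cone of movable curves.
\end{rem}

\part{COROLLARIES} \label{part:III}

\section{The cone of curves of a pair of log general type} \label{sec:cone}

\begin{proof}[Proof of Corollary \ref{cor:cone}]
The cone $\NE(X)$ is closed and contains no line, so it is generated by its extremal rays. Those on which $K_X + \Delta$ is positive are covered by Theorem \ref{thm:main}. This proves (1).

For (2), let $R$ be an extremal ray with $(K_X + \Delta) \cdot R \le 0$. Write $K_X + \Delta \sim_\Q A + E$, with $A$ ample and $E$ effective. Then $E \cdot R < 0$. For small rational $\varepsilon > 0$, the pair $(X, \Delta + \varepsilon E)$ is klt and $(K_X + \Delta + \varepsilon E) \cdot R < 0$. By the cone theorem \cite[Thm.~3.7]{KM98}, the ray $R$ is spanned by a rational curve.
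\end{proof}

\section{A Schwarz lemma and a Milnor--Wood inequality} \label{sec:Schwarz}

\begin{proof}[Proof of Corollary \ref{cor:dominate}]
The class $n^4 r (K_X + \Delta) - L$ is nonnegative on every curve in the set $\mathcal S$ of Corollary \ref{cor:cone}, and therefore on $\NE(X)$.
\end{proof}

In the next two corollaries, $(X, \Delta)$ is a projective log canonical pair of dimension $n$ such that $r(K_X + \Delta)$ is ample and Cartier. The conclusions hold for \emph{every} curve, however large its genus is in comparison with its degree.

\begin{cor}[Algebraic Schwarz lemma] \label{cor:Schwarz}
Let $Y$ be a projective variety with an ample divisor $H$. Assume that $2g(\Gamma) - 2 \ge \varepsilon \, H \cdot \Gamma$ for some $\varepsilon > 0$ and all irreducible curves $\Gamma \subset Y$. Then for every morphism $f \colon X \to Y$ and every curve $C \subset X$,
\[ f^* H \cdot C \le \frac{n^4 r}{\varepsilon} \, (K_X + \Delta) \cdot C. \]
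\end{cor}

\begin{proof}
If $f$ contracts an irreducible curve $C$, then $f^* H \cdot C = 0$. Otherwise the Riemann--Hurwitz formula for $C \to f(C)$ gives $2g(C) - 2 \ge \varepsilon \, f^* H \cdot C$. Now apply Corollary \ref{cor:dominate} to $L = \varepsilon f^* H$.
\end{proof}

\begin{cor}[Milnor--Wood inequality] \label{cor:MW}
Let $L$ be an $\R$-Cartier divisor on $X$ whose class in $H^2(X, \R)$ has finite Gromov norm $\|L\|_\infty$. Then for every curve $C \subset X$,
\[ |L \cdot C| \le 2 n^4 r \, \|L\|_\infty \, (K_X + \Delta) \cdot C. \]
\end{cor}

\begin{proof}
A closed surface of genus $g$ has simplicial volume $\max\{4g - 4, 0\}$, see \cite{Gro82}. So every irreducible curve satisfies $|L \cdot C| \le 2 \|L\|_\infty \max \{ 2g(C) - 2, 0 \}$. Apply Corollary \ref{cor:dominate} to $\pm L/(2t)$ for $t > \|L\|_\infty$, and let $t$ tend to $\|L\|_\infty$.
\end{proof}

Finally, Theorem \ref{thm:cover} shows that no nef class can do substantially better than the log canonical class in an inequality of Lang--Vojta type.

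\begin{cor}
In the setting of Theorem \ref{thm:cover}, assume that $L \cdot C \le e_\Sigma(C)$ for all irreducible curves not contained in some fixed proper closed subset containing $\Sigma$. Then $c \, (K_X + \Delta) - L$ is pseudoeffective.
\end{cor}

\begin{proof}
For the curves given by Theorem \ref{thm:cover} we have $0 < (K_X + \Delta) \cdot C \le c\tau \, L \cdot C$, so $L \cdot C > 0$. Also $L \cdot C \le e_\Sigma(C) \le c\tau \, L \cdot C$. Hence $\tau \ge 1/c$.
\end{proof}

\end{document}
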